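\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\Sing}{\operatorname{Sing}}
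\newcommand{\VSing}{\operatorname{VSing}}
\newcommand{\nz}{\smallsetminus\{0\}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Uniform Diophantine approximation on analytic manifolds\\ via nearly tangent rational subspaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Khintchine's construction of totally irrational singular vectors, including its recent form based on total density, needs two free parameters. We give a construction that needs only one, and use it to determine all connected real analytic submanifolds of $\R^n$ of positive dimension that contain such vectors. Apart from rational hyperplanes there is exactly one obstruction: straight lines defined over a number field of degree $(n+1)/2$. On every other manifold $\cM$ the totally irrational very singular vectors have packing dimension at least $\dim\cM-\frac n{n+1}$, and this bound is sharp. No curvature or Diophantine condition is imposed. For instance, every totally irrational vector can be extended by one coordinate to a totally irrational singular vector.
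\end{abstract}

\section{Introduction}

{\it Theorems labelled by letters are quoted from the literature. Numbered statements are proved here.}

\subsection{The Khintchine--Jarn\'{\i}k theorem on manifolds}

We write $\|\cdot\|$ for the Euclidean norm and put $\psi_w(t)=t^{-w}$. Given $\bx\in\R^n$ and a positive function $\psi$, consider the system
\begin{equation}\label{system}
|\bq\cdot\bx-p|\le\psi(t),\qquad \|\bq\|\le t
\end{equation}
in the unknowns $\bq\in\Z^n\nz$ and $p\in\Z$.

\begin{definition}
The vector $\bx$ is \underline{$\psi$-uniform} if \eqref{system} is solvable for all large $t$. It is \underline{singular} if it is $c\psi_n$-uniform for every $c>0$, and \underline{very singular} if it is $\psi_w$-uniform for some $w>n$. It is \underline{totally irrational} if it lies in no rational affine hyperplane. The sets of singular and very singular vectors are denoted by $\Sing_n$ and $\VSing_n$, and a star indicates their totally irrational parts.
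\end{definition}

Points of rational hyperplanes are trivially very singular. Khintchine \cite{Kh} showed that there are no other singular points when $n=1$. For $n\ge2$, he and Jarn\'{\i}k \cite{Ja} constructed totally irrational $\psi$-uniform vectors with $\psi$ decaying arbitrarily fast. Kleinbock, Moshchevitin and Weiss found such vectors on submanifolds.

\begin{thm}[\cite{KMW,KMWW}]\label{thmA}
Let $\cM\subset\R^n$ be a connected real analytic submanifold of dimension at least $2$ that lies in no rational hyperplane. Then for any non-increasing positive $\psi$ the totally irrational $\psi$-uniform points of $\cM$ form an uncountable dense subset of $\cM$.
\end{thm}

The mechanism behind Theorem \ref{thmA} was isolated in \cite{KMWW} under the name of \emph{total density}. One moves along a resonant set $\cM\cap\{\bq\cdot\bx=p\}$ until it meets another one, and then moves along the new set. Hong, Kleinbock and Neckrasov \cite{HKN} showed that this remains possible under severe restrictions on $p$ and $\bq$. It is no longer possible when $\bx$ is restricted to a curve, because the resonant sets are then discrete.

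\subsection{Curves and exceptional lines}

The question of which manifolds contain totally irrational singular vectors is raised in \cite[\S1.3]{KMW}. For curves it has been approached by explicit arithmetic constructions.

\begin{thm}\label{thmB}
The set $\VSing_2^*$ meets
\begin{itemize}
\item[\rm(1)] every nonempty smooth conic defined over $\Q$ {\rm(Roy \cite{R1,R2})};
\item[\rm(2)] the graph of every polynomial in $\Q[x]$ of degree at least $3$ {\rm(Moshchevitin \cite{Mo})}.
\end{itemize}
\end{thm}

According to \cite[Remark 2]{Mo}, no other curves, apart from lines, were known to meet $\Sing_n^*$. We answer the question for all analytic manifolds. The answer involves the following objects, which exist only for odd $n$.

\begin{definition}
A line in $\R^n$ is \underline{exceptional} if it lies in no rational hyperplane and is defined over a number field $K\subset\R$ of degree $(n+1)/2$, that is, contains two distinct points of $K^n$.
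\end{definition}

\begin{theorem}\label{classification}
Let $n\ge1$ and let $\cM\subset\R^n$ be a connected real analytic submanifold of positive dimension. The following are equivalent:
\begin{itemize}
\item[\rm(i)] $\cM$ contains a totally irrational singular vector;
\item[\rm(ii)] $\cM\cap\VSing_n^*$ is uncountable and dense in $\cM$;
\item[\rm(iii)] $\cM$ lies neither in a rational hyperplane nor in an exceptional line.
\end{itemize}
\end{theorem}

When $n=1$ the real line is itself exceptional. Thus Khintchine's observation that singular numbers are rational is the first in a series of obstructions, one for each odd $n$, and the theorem says that there are no others. Lines are the extreme case of the theorem, since they have no curvature and their Diophantine properties are arbitrary. Here is one consequence.

\begin{corollary}\label{extension}
Let $n\ge 2$. For every totally irrational $\by\in\R^{n-1}$ there is an uncountable dense set of $x\in\R$ with $(\by,x)\in\VSing_n^*$.
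\end{corollary}

\begin{proof}
The line $\{\by\}\times\R$ lies in no rational hyperplane. Any field over which it is defined contains $1,y_1,\dots,y_{n-1}$, so has degree at least $n>(n+1)/2$.
\end{proof}

We keep Khintchine's scheme of nested neighborhoods and replace total density by a quantitative property. Suppose that the smallest rational subspace through a resonant point is \emph{nearly tangent} to the curve. It then provides good approximations on a longer arc than usual, and Minkowski's theorem alone gives a new resonant point of suitable height on this arc. The main work is to get from there to another nearly tangent subspace. This is the step that fails on exceptional lines. An intermediate vector linking two rational subspaces is also the key to Moshchevitin's construction \cite{Mo}, where it is written down explicitly by means of continued fractions.

\subsection{The structure of the paper}

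In \S\ref{main} we state two quantitative theorems, deduce Theorem \ref{classification} and give examples. In \S\ref{geometry} we describe the rational subspaces through resonant points of a curve. The inductive step is carried out in \S\ref{step}, and the main results are proved in \S\ref{proofs}. Their optimality is discussed in \S\ref{optimal}. The proof of Lemma \ref{kronecker}, a quantitative statement of Kronecker type used in \S\ref{step}, is postponed to \S\ref{technical}.

\section{Main results}\label{main}

\subsection{Two general theorems}

We write $\dim_P$ and $\dim_H$ for packing and Hausdorff dimension. The size of the whole singular set is known, by work of Cheung \cite{Ch} and Cheung--Chevallier \cite{CC} for $\dim_H$, and of Das, Fishman, Simmons and Urba\'nski \cite{DFSU} for $\dim_P$.

\begin{thm}\label{thmC}
For $n\ge2$ one has $\dim_H\Sing_n=\dim_P\Sing_n=n-\frac n{n+1}$.
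\end{thm}

Upper bounds for the Hausdorff dimension of singular vectors on affine subspaces were obtained by Shah and Yang \cite{SY2}. We show that for packing dimension the codimension $\frac n{n+1}$ is never exceeded, unless there are no totally irrational singular points at all.

\begin{theorem}\label{curves}
Let $\mathcal C\subset\R^n$ be a real analytic arc that lies neither in a rational hyperplane nor in an exceptional line. For every $\varepsilon>0$ there is $w>n$ such that the totally irrational $\psi_w$-uniform points of $\mathcal C$ form a set of packing dimension at least $\frac1{n+1}-\varepsilon$.
\end{theorem}

\begin{theorem}\label{manifolds}
If $\cM$ is as in Theorem \ref{classification} and satisfies {\rm(iii)}, then for every nonempty open $\mathcal U\subset\cM$
$$
\dim_P(\mathcal U\cap\VSing_n^*)\ge\dim\cM-\frac n{n+1}.
$$
\end{theorem}

Equality holds for almost every translate of $\cM$ (Proposition \ref{sharp}), and the statement would be false with $\dim_H$ in place of $\dim_P$ (Proposition \ref{hausdorff}).

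\subsection{Proof of Theorem \ref{classification}}

Theorem \ref{manifolds} gives (iii)$\Rightarrow$(ii), and (ii)$\Rightarrow$(i) is clear. The remaining implication is the following fact.

\begin{proposition}\label{exceptional}
An exceptional line contains no totally irrational singular vector.
\end{proposition}

\begin{proof}
Let $K$ be as in the definition and $r=[K:\Q]$, so that $n=2r-1$. Let $\bx$ be a singular point of the line. Choose $b_1,b_2\in\cO_K^{n+1}$ spanning the plane generated by the vectors $(1,\by)$ with $\by$ on the line. The map $\pi(u)=(b_1\cdot u,b_2\cdot u)$ is injective on $\Q^{n+1}$, and $f(u)=u\cdot(1,\bx)$ is a nonzero real linear function of $\pi(u)$.

There are nonzero integer vectors $u_i$ with $\|u_i\|\ll2^i$ and $f(u_i)=o(2^{-in})$. The algebraic integer $\det(\pi u_i,\pi u_{i+1})$ is $o(2^{i(1-n)})$, and its other $r-1$ conjugates are $O(4^i)$. Its norm is therefore $o(1)$, so it vanishes for all $i\ge i_0$, say. Thus $\pi u_i=\lambda_i\pi u_{i_0}$, where the numbers $\lambda_i\in K\nz$ have a common denominator and have conjugates $O(2^i)$. Hence $|\lambda_i|\gg2^{-i(r-1)}$. Since $f(u_i)=\lambda_if(u_{i_0})$, we get $f(u_{i_0})=0$.
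\end{proof}

This is an instance of Dani's principle that divergent trajectories are degenerate in $\Q$-rank one \cite{Da}; compare \cite{DR}. Subspaces defined over number fields also occur among the obstructions to equidistribution found by Shah and Yang \cite{SY1}. By Theorem \ref{classification}, only the lines among those subspaces obstruct the existence of singular vectors.

\subsection{Other applications and examples}

\begin{example}
The line $\{(\sqrt2,x,\sqrt2x)\}$ is exceptional and misses $\Sing_3^*$. The line $\{(\sqrt2,x,\sqrt3x)\}$ and the plane curve $\{(\sqrt2,x,\sqrt2x,x^2,\sqrt2x^2)\}\subset\R^5$ both satisfy (iii).
\end{example}

\begin{example}
For even $n$, rational hyperplanes are the only obstruction. In particular, every analytic arc in $\R^2$ that is not part of a rational line meets $\VSing_2^*$ in a set of packing dimension at least $1/3$.
\end{example}

\begin{example}
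For $n\ge2$ every nondegenerate analytic curve satisfies (iii). For the curve $(x,\dots,x^n)$ we find that the transcendental numbers whose uniform exponent of approximation by polynomials of degree at most $n$ exceeds $n$ form a set of packing dimension at least $\frac1{n+1}$.
\end{example}

\section{Rational subspaces through points of a curve}\label{geometry}

Fix an arc as in Theorem \ref{curves} and put $d=n+1$. We map a compact subarc to the unit sphere by $\bx\mapsto(1,\bx)/\|(1,\bx)\|$ and parametrize the image by arc length. This gives an injective map $\phi:J\to\R^d$, analytic near the compact interval $J$, with $\phi(s),\phi'(s)$ orthonormal. Each $u\in\R^d$ is regarded as a function on $J$:
$$u(s):=u\cdot\phi(s).$$
Constants implied by $\ll$, $\asymp$ and $O(\cdot)$ depend only on the curve, unless indicated otherwise.

Let $E$ be the linear span of $\phi(J)$. It does not change when $J$ shrinks, $\dim E\ge2$, and no nonzero rational vector is orthogonal to $E$. For $v\in\Q^d\nz$ put
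$$
W(v)=\{u\in\Q^d:\ u|_E\in\R\,v|_E\},
$$
where $u|_E$ is the linear form $a\mapsto a\cdot u$ on $E$. All elements of $W(v)$ vanish at every zero of $v$.

\subsection{The number field attached to the curve}

The dimension formula below is related to Lov\'asz's formula for generic hyperplane sections of a family of subspaces \cite{Lo}. We give a direct proof.

\begin{lemma}\label{structure}
There are a number field $K\subset\R$ of degree $r$, linearly independent vectors $b_1,\dots,b_m\in\cO_K^d$ whose real span contains $E$, and a nonconstant homogeneous polynomial $D$ on $\CC^d$ with the following property. Put $\pi u=(b_1\cdot u,\dots,b_m\cdot u)$. If $v\in\Q^d$ and $D(v)\ne0$, then
$$
W(v)=\{u\in\Q^d:\ \pi u\in K\pi v\}\qquad\text{and}\qquad\dim_\Q W(v)=d-r(m-1).
$$
\end{lemma}

\begin{proof}
The dot product is extended bilinearly to $\CC^d$. For $v\in\CC^d$ let $W_\CC(v)$ be the space of $u\in\CC^d$ such that
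$$
(a\cdot u)(a'\cdot v)=(a'\cdot u)(a\cdot v)\quad\text{for all }\sigma\in\operatorname{Aut}(\CC)\text{ and }a,a'\in\sigma(E_\CC).
$$
The span of these bilinear equations is invariant under $\operatorname{Aut}(\CC)$, hence defined over $\Q$. So $W_\CC(v)=W(v)\otimes\CC$ for rational $v\neq0$. Over the Zariski open set $\Omega$ where $\dim W_\CC(v)$ is minimal, the pairs $(v,u)$ with $u\in W_\CC(v)$ form a vector bundle $\mathcal X$. It is an irreducible variety defined over $\Q$.

The rational function $\lambda=(a\cdot u)/(a\cdot v)$ on $\mathcal X$ is the same for all $a\in E_\CC\nz$. Put
$$
F=\{a\in\CC^d:\ a\cdot u=\lambda\,(a\cdot v)\text{ on }\mathcal X\}\supset E_\CC,\qquad m=\dim F.
$$
The space $\sigma F$ is attached in the same way to $\sigma\lambda$. Thus distinct conjugates $F_1,\dots,F_j$ of $F$ have distinct functions $\lambda_1,\dots,\lambda_j$. Take $(v,u)\in\mathcal X$ such that $v\not\perp F_i$ for all $i$ and the values $\lambda_i(v,u)$ are distinct. Let $\Psi:\CC^d\to\CC^d$ be the derivative at $v$ of a local holomorphic section of $\mathcal X$ through $(v,u)$. Differentiating $a\cdot u=\lambda_i(a\cdot v)$ along this section gives
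$$
\Psi^\top a=\lambda_i(v,u)\,a\qquad\text{for }a\in F_i\cap v^\perp.
$$
So the sum of the $(m-1)$-dimensional spaces $F_i\cap v^\perp$ is direct, and $j\le d$.

Therefore $F$ has finitely many conjugates $F_1,\dots,F_r$, and its field of definition $K$ is a number field of degree $r$. Complex conjugation fixes $\lambda$, so $K\subset\R$. Choose a basis $b_i\in\cO_K^d$ of $F$. On a nonempty Zariski open cone in $\Omega$ we have $v\not\perp F_i$ for all $i$, and $\sum_i(F_i\cap v^\perp)$ is direct. For such $v$ the space $W_\CC(v)$ is the annihilator of this sum: one inclusion is the definition of $F_i$, and the other holds because each $\sigma(E_\CC)$ lies in some $F_i$. Both assertions follow.
\end{proof}

Put $l=r(m-1)$ and $k=d-l\ge 1$. Since $\pi:\Q^d\to K^m$ is injective, $d\le rm$, and so $k\le r\le l$. The equality $k=l$ would mean that $m=2$ and $d=2r$, so that the curve lies in an exceptional line. Hence
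\begin{equation}\label{kl}
1\le k<l,\qquad\text{and}\qquad d<2r\ \text{ if }m=2.
\end{equation}
This is the only way in which we use the exclusion of exceptional lines.

\subsection{Accidental common zeros are rare}

We need the following special case of the Habegger--Pila version of the Pila--Wilkie theorem.

\begin{thm}[{\cite[Corollary 7.2]{HP}}]\label{thmD}
Let $\mathcal Z\subset\R^h\times\R$ be definable in the o-minimal structure $\R_{\rm an}$, and let $\varepsilon>0$. There is $c>0$ with the following property. Suppose that for some $R\ge1$ there are more than $cR^\varepsilon$ numbers $s$ such that $(y,s)\in\mathcal Z$ for some $y\in\Z^h$ with $\|y\|\le R$. Then $\mathcal Z$ contains a continuous path whose projection to $\R^h$ is semialgebraic and whose projection to $\R$ is nonconstant.
\end{thm}

\begin{lemma}\label{sparse}
One can choose $D$ in Lemma \ref{structure}, $N\in\N$ and $v_0\in\Z^d$ so that the set
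$$\cG=\{v\in v_0+N\Z^d:\ D(v)\ne0\}$$
has the following property. For every $\varepsilon>0$, at most $O_\varepsilon(R^\varepsilon)$ points of $J$ are common zeros of some $v\in\cG$ and some $u\in\Z^d\smallsetminus W(v)$ with $\|u\|,\|v\|\le R$.
\end{lemma}

\begin{proof}
Let $Y$ be the Zariski closure of $\phi(J)$ in $\mathbb P(E_\CC)$. By analyticity $Y$ is irreducible and every subarc is Zariski dense in it. A general hyperplane section of $Y$ spans the hyperplane, and is irreducible if $\dim Y\ge2$ \cite[Proposition 18.10]{Ha}. Replace $D$ by a multiple so that this applies to $Y\cap v^\perp$ whenever $v\in\CC^d$ and $D(v)\ne0$.

\smallskip\noindent{\bf Case 1: $\dim Y\ge2$.} Consider the conditions
\begin{equation}\label{open}
D(v)\neq0,\qquad u|_E\text{ and }v|_E\text{ are linearly independent}.
\end{equation}
For complex $u,v$ they imply $\dim(Y\cap v^\perp\cap u^\perp)\le\dim Y-2$. Apply Theorem \ref{thmD} to the set of $(v,u,s)\in\R^{2d}\times J$ satisfying \eqref{open} and $u(s)=v(s)=0$. If the bound fails, we obtain a path along which $s$ varies while $(v,u)$ stays in a complex algebraic set of dimension at most $1$. The union of the sets $Y\cap v^\perp\cap u^\perp$, over the points of this algebraic set that satisfy \eqref{open}, is constructible of dimension less than $\dim Y$. It contains a subarc, which is impossible.

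\smallskip\noindent{\bf Case 2: $\dim Y=1$.} The curve $Y$ is defined over a finitely generated field $\mathbb F$. The variety $\{(y,v):y\in Y,\ v\cdot y=0\}$ is irreducible and generically finite over the $v$-space. Hence the points of $Y\cap v^\perp$ are conjugate over $\mathbb F$ for all $v\in\mathbb F^d$ outside a thin set \cite[\S9.2]{Se}. The rational points of this set form a thin subset of $\Q^d$ \cite[Proposition 2.1]{BL}. By Schinzel's form of Hilbert's irreducibility theorem \cite{Sc}, a thin subset of $\Q^d$ misses some class $v_0+N\Z^d$. If now $v\in\cG$, a rational $u$ vanishing at one point of $Y\cap v^\perp$ vanishes at all of them, hence on $E\cap v^\perp$. So $u\in W(v)$, and there is nothing to count.
\end{proof}

\subsection{Nearly tangent subspaces}

For $v\in\cG$ and a zero $\alpha$ of $v$, define the \underline{angle}
$$
\vartheta(v,\alpha)=\max\{|w'(\alpha)|:\ w\in W(v)\otimes\R,\ \|w\|=1\}.
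$$
It is the distance from $\phi'(\alpha)$ to the rational subspace $W(v)^\perp\ni\phi(\alpha)$. Each such $w$ satisfies $\pi w=\lambda\pi v$ and $w'=\lambda v'$ for some real $\lambda$, so
\begin{equation}\label{angle}
\vartheta(v,\alpha)\ll|v'(\alpha)|/\|\pi v\|.
\end{equation}
The next lemma says that a small angle can be forced by prescribing the direction of $v$.

\begin{lemma}\label{target}
After $J$ is replaced by a subinterval, there is $a_0\ge1$ with the following property. For all small $\theta>0$ and all $\alpha\in J$ there is a unit vector $z$ with $z(\alpha)=0$ such that, whenever $u\in\R^d\nz$ and $\beta\in J$ satisfy
$$
\big\|u/\|u\|-z\big\|\le\theta^{a_0},\qquad|\beta-\alpha|\le\theta^{a_0},
$$
one has
\begin{itemize}
\item[\rm(a)] $D(u)\ne0$ and $|u'(\beta)|\ge\theta^{a_0}\|u\|$;
\item[\rm(b)] $\vartheta(u,\beta)\le\theta$, provided that $u\in\cG$ and $u(\beta)=0$.
\end{itemize}
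\end{lemma}

\begin{proof}
We first ignore the requirement $D(u)\neq0$ in (a). If $m\ge3$, take a unit vector $z$ in the real span of the $b_i$ with $z(\alpha)=0$ and $z'(\alpha)=\theta^2$. Then $\|\pi z\|\gg1$, and $a_0=3$ works by \eqref{angle}.

Let $m=2$, so that $b_1,b_2$ span $E$. Let $\sigma$ run through the embeddings of $K$ into $\CC$. By \eqref{kl}, $\pi(\Q^d)\ne K^2$. Using the trace form, we may change the basis so that
\begin{equation}\label{trace}
\textstyle\sum_\sigma b_1^\sigma=0.
\end{equation}
Consider the map $z\mapsto\big((b_1^\sigma\cdot z)/(b_2^\sigma\cdot z)\big)_\sigma$, defined for those real $z$ for which no denominator vanishes. It takes values in $K\otimes\R=\R\times\R^{r-1}$, the first factor corresponding to $\sigma=\rm id$. Its image is semialgebraic. It also contains $K$, since $d>r$ implies that every $K$-line in $K^2$ meets $\pi(\Q^d)$ nontrivially. So the complement of the image has dimension less than $r$, and the image is dense in $\{x\}\times\R^{r-1}$ for all but finitely many $x$.

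Write $\phi=c_1b_1+c_2b_2$. Shrink $J$ so that $c_1c_2$ does not vanish and $-c_2/c_1$ avoids these values of $x$. Then for all $\alpha\in J$ and $\theta>0$ there is a unit vector $z$ with $z(\alpha)=0$ for which
$$
\min\Big(|z'(\alpha)|,\ \min_{\sigma\ne\rm id}\big(\theta^2|b_2^\sigma\cdot z|-|b_1^\sigma\cdot z|\big)\Big)>0.
$$
Choose $z$ to maximize this quantity. The maximum is continuous in $\alpha$, so its minimum over $\alpha\in J$ is positive. Since $\phi(J)$ is a circular arc, this minimum is a semialgebraic function of $\theta$. It therefore exceeds $\theta^{a_0-1}$ for some $a_0$ and all small $\theta$.

For $u,\beta$ as in the statement we obtain the bound for $u'(\beta)$, and $|b_1^\sigma\cdot u|<\theta^2|b_2^\sigma\cdot u|$ for $\sigma\ne\rm id$. In the situation of (b), let $w\in W(u)\otimes\R$ be a unit vector. Each pair $(b_1^\sigma\cdot w,b_2^\sigma\cdot w)$ is a multiple of the corresponding pair for $u$, so $b_1^\sigma\cdot w=O(\theta^2)$ for $\sigma\neq\rm id$. By \eqref{trace} also $b_1\cdot w=O(\theta^2)$. Now $w(\beta)=0$ gives $b_2\cdot w=O(\theta^2)$, and so $w'(\beta)=O(\theta^2)$.

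Finally, $D$ vanishes identically on only finitely many of the hyperplanes $\phi(\alpha)^\perp$, and we remove them by shrinking $J$. By compactness and equivalence of norms on polynomials of bounded degree, the ball of radius $\rho=\theta^{a_0}/4$ about $z$ in $\phi(\alpha)^\perp$ contains a point where $|D|\gg\rho^{\deg D}$. Normalize this point, use it in place of $z$, and increase $a_0$.
\end{proof}

\section{A substitute for total density}\label{step}

Fix $0<\delta<1/2$. Let $C$ be a large constant, and put
$$\kappa=\frac1{10C},\qquad\gamma=\frac\kappa{5dC}.$$

\begin{definition}
A point $s\in J$ is \underline{covered} on $[t_1,t_2]$ if for every $t$ in this interval there is $u\in\Z^d\nz$ with $\|u\|\le t$ and $|u(s)|\le t^{-n-\gamma}$. A \underline{node} is a triple $(v,\alpha,B)$ with $v\in\cG$ and $B>1$ such that its \underline{interval} $[\alpha-B^{-d-2},\alpha+B^{-d-2}]$ lies in $J$ and
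\begin{itemize}
\item[(N1)] $v(\alpha)=0$, $\ \|v\|\le B$, $\ |v'(\alpha)|\ge1$;
\item[(N2)] $\vartheta(v,\alpha)\le B^{-\kappa}$;
\item[(N3)] every $u\in\Z^d$ with $u(\alpha)=0$ and $\|u\|\le B^{2C}$ lies in $W(v)$.
\end{itemize}
\end{definition}

\begin{proposition}\label{children}
If $C$ is large enough, then for every node $(v,\alpha,B)$ with $B$ large enough there are $B_+\ge B^2$ and at least $B_+^{1-\delta}$ nodes $(u,\beta,B_+)$ with the following properties. The points $\beta$ lie within $B^{-d-3}$ of $\alpha$, are at least $B_+^{-d-\delta}$ apart, and are covered on $[B,B_+]$.
\end{proposition}

The proof occupies the rest of this section.

\subsection{Preparations}

Put $X=B^C$. We write $x\preceq y$ if $x\le B^cy$ with $c$ independent of $C$ and of the node, and $x\approx y$ if $x\preceq y\preceq x$. The constant $C$ is chosen after all such exponents, and the lower bound for $B$ after $C$. Thus any fixed positive power of $X$ absorbs the factors $B^c$.

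The proof splits into three cases, defined in terms of two large constants $A_1$ and $A_2$, chosen in this order. Up to the end of Case 1 the implied exponents depend only on the curve. In Case 2 they may also depend on $A_1$, and in Case 3 on both constants.

Write $W=W(v)\otimes\R$, $\Lambda=W\cap\Z^d$, $\vartheta=\vartheta(v,\alpha)$, and
$$
f(u)=u(\alpha),\qquad g(u)=u'(\alpha),\qquad\tau_u=-g(u)/f(u).
$$
Then $B^{-1}\le\vartheta\le B^{-\kappa}$. By Lemma \ref{structure}, $W$ is cut out by equations with integer coefficients $O(B)$. So the rank $k$ lattice $\Lambda$ has a basis of vectors of norm $\preceq1$, and its covolume $H$ satisfies $1\le H\preceq1$.

Near $\alpha$ we use the parameter $\tau=g(v)/v(s)$. The function $v(s)/g(v)$ has derivative $1+O(B|s-\alpha|)$. Hence each $\tau$ with $|\tau|\ge B^{d+4}$ determines a point $s(\tau)=\alpha+1/\tau+O(B\tau^{-2})$ of the interval of the node, and $s(\tau)$ is a $2$-bi-Lipschitz function of $1/\tau$. By Taylor's formula,
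\begin{equation}\label{taylor}
\tau\,u\big(s(\tau)\big)=f(u)\tau+g(u)+O\big(B\|u\|/|\tau|\big)\qquad(u\in\R^d).
\end{equation}
For $w\in W$ the function $w(\cdot)$ is a multiple of $v(\cdot)$, so $w(s(\tau))=g(w)/\tau$ exactly.

\begin{lemma}\label{cover}
If $T\ge X^{1/5}$ and $|\tau|\ge\vartheta HT^{l+2\gamma}$, then $s(\tau)$ is covered on $[B,T]$.
\end{lemma}

\begin{proof}
For $dH\le t\le T$, Minkowski's theorem gives $w\in\Lambda\nz$ with $\|w\|\le t$ and $|g(w)|\ll\vartheta Ht^{1-k}$. Since $k-1+l=n$, we get $|w(s(\tau))|\ll t^{-n-\gamma}T^{-\gamma}$. For $B\le t\le dH$ use $v$, for which $|v(s(\tau))|\le B^2X^{-1/5}$.
\end{proof}

Each of the three cases will be concluded by the next lemma.

\begin{lemma}\label{finish}
Let $B_+\ge X^{1/5}$. Let $U\subset\cG$ consist of at least $2B_+^{1-\delta}$ vectors, on which $f$ is constant and the values of $g$ differ pairwise by at least $1$. Suppose that all $u\in U$ satisfy
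\begin{equation}\label{sizes}
\|u\|\le B_+,\qquad|f(u)|\ge B_+^{1-l-\delta/2},\qquad|g(u)|\ge2,\qquad|\tau_u|\ge B^3B_+.
\end{equation}
Then each $u\in U$ has a zero $\beta_u=s(\tau)$ with $|\tau/\tau_u-1|\le1/8$ and $|u'(\beta_u)-g(u)|\le1$. If every $\beta_u$ is covered on $[B,B_+]$ and satisfies $\vartheta(u,\beta_u)\le B_+^{-\kappa}$, then the conclusion of Proposition \ref{children} holds.
\end{lemma}

\begin{proof}
For $|\tau|\ge|\tau_u|/2$ the error in \eqref{taylor} is $O(B^{-2})$. The intermediate value theorem gives a zero with $|f(u)\tau+g(u)|\le1/4$. It satisfies $|\beta_u-\alpha|\ll B^{-3}B_+^{-1}$, and the first assertion follows. The values of $1/\tau$ for different $u$ differ by $\gg|f(u)|B_+^{-2}$. Since $l+1\le d$, the points $\beta_u$ are separated as required. The triples $(u,\beta_u,B_+)$ satisfy (N1) and (N2), and by Lemma \ref{sparse} all but $O_C(B_+^{1/2})$ of them satisfy (N3).
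\end{proof}

\subsection{Case 1: a very good approximation outside $W$}

Suppose that there are $T_0\in[X^{1/2},X^2]$ and $y_0\in\Z^d\smallsetminus W$ with
$$
\|y_0\|\le T_0,\qquad|f(y_0)|\le B^{-A_1}T_0^{1-l}.
$$
By (N3), $f(y_0)\neq0$. We first balance $y_0$ with a unit of $K$.

Put $p(y)=\pi v\wedge\pi y$. On $\Q^d$ this map has kernel $W(v)$. Comparing dimensions, we see that its image is the whole $K$-space $\pi v\wedge K^m$. In fixed bases $p$ is an integer matrix with entries $O(B)$. By Cramer's rule there is a positive integer $q\preceq1$ such that, for each $\xi$ in the image with coordinates in $\cO_K$, we have $q\xi=p(y)$ for some $y\in\Z^d$ with $\|y\|\preceq\max_\sigma\|\xi^\sigma\|$. Moreover, $f(y)$ is a real linear function of $\pi y$ that vanishes at $\pi v$. So $p(y)=\lambda p(y_0)$ implies $f(y)=\lambda f(y_0)$.

Let $\rho_\sigma=\|p(y_0)^\sigma\|\preceq T_0$, and put
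$$
\rho=\rho_{\rm id},\qquad R=\Big(\prod_\sigma\rho_\sigma\Big)^{1/r}\ge1,\qquad\Delta=\frac\rho{|f(y_0)|}\ge B^{A_1}\rho\,T_0^{l-1}.
$$
By Dirichlet's unit theorem there is a unit $\eta$ with $|\eta^\sigma|\rho_\sigma\asymp R$ for all $\sigma$. Taking $\xi=\eta p(y_0)$, we obtain $y_1\in\Z^d$ with
$$
\|y_1\|\preceq R,\qquad\|p(y_1)\|\approx R,\qquad|f(y_1)|\approx R/\Delta.
$$
The number $R^l=\prod_\sigma\rho_\sigma^{m-1}$ is a product of $l$ factors, one of which is $\rho$. Hence
\begin{equation}\label{Delta}
\Delta\succeq B^{A_1}R^l.
\end{equation}
If $m=2$, then $\rho\ll B|f(y_0)|$, which contradicts \eqref{Delta} for large $A_1$. So $m\ge3$ and $l\ge2r$. From $R\ge1$ we get $\rho\succeq T_0^{1-r}$, and therefore $\Delta\ge T_0^{l-r}\ge X^{l/4}$.

Let $a$ be a large constant depending only on the curve, and define $T$ and $\Theta$ by
$$
\Theta=B^aT^\kappa,\qquad T^l\Theta^2=\Delta.
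$$
Then $T\ge X^{1/5}$ and $\Theta\le T^{\delta/10}$. Since $R^{2\kappa}\le X^{6\kappa}\le B$, \eqref{Delta} gives $T\ge R$ once $A_1$ is large in terms of $a$. Put $y=N\lfloor T/R\rfloor y_1$, and consider the vectors
$$
u=y+jv,\qquad j\equiv1\ ({\rm mod}\ N),\qquad T/\Theta\le g(u)\le2T/\Theta.
$$
There are $\succeq T/\Theta$ of them. As $D(v)\ne0$, all but $\deg D$ of them lie in $\cG$; these form the set $U$. Using $p(u)=p(y)$, we find, with exponents independent of $a$,
$$
\|u\|\preceq T,\qquad\|\pi u\|\succeq T,\qquad|f(u)|\approx T^{1-l}\Theta^{-2},\qquad|\tau_u|\approx T^l\Theta.
$$
Since $l\ge2$, Lemma \ref{finish} applies with some $B_+\approx T$, $B_+\ge T$. By \eqref{angle}, $\vartheta(u,\beta_u)\preceq\Theta^{-1}$. For large $a$ this gives $\vartheta(u,\beta_u)\le B_+^{-\kappa}$. As $2\gamma\le\kappa$, we also have $|\tau_u|\ge2\vartheta HB_+^{l+2\gamma}$, so $\beta_u$ is covered on $[B,B_+]$ by Lemma \ref{cover}. This settles Case 1.

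\subsection{Case 2: a very good approximation inside $W$}

From now on $A_1$ is fixed, and we assume that for $T\in[X^{1/2},X^2]$
\begin{equation}\label{Q}
y\in\Z^d\smallsetminus W,\quad\|y\|\le T\quad\Longrightarrow\quad|f(y)|>B^{-A_1}T^{1-l}.
\end{equation}
The orthogonal projection $\bar\Lambda$ of $\Z^d$ to $W^\perp$ is a lattice of rank $l$ and covolume $1/H$. Each of its points lifts to an integer vector at distance $\preceq1$ from it. For $T\in[X^{2/3},X^{3/2}]$ consider on $W^\perp$ the norm
$$
\|y\|_T=\max\big(\|y\|/T,\ HT^{l-1}|f(y)|\big).
$$
By Minkowski's second theorem the product of the successive minima of $\bar\Lambda$ is $\asymp1$. By \eqref{Q} the first one is $\succeq1$, so all of them are $\approx1$. Thus there are $l$ integer vectors $y$, independent modulo $W$, with
\begin{equation}\label{basis}
\|y\|\preceq T,\qquad|f(y)|\preceq T^{1-l}.
\end{equation}
Rounding coordinates with respect to these vectors and a short basis of $\Lambda$, we see that for some $c\ge 1$
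\begin{equation}\label{round}
\text{for every }x\in\R^d\text{ there is }y\in\Z^d\text{ with }\|y-x\|\le B^cT,\ \ |f(y-x)|\le B^cT^{1-l}.
\end{equation}

Let $z$ be given by Lemma \ref{target} for $\alpha$ and $\theta=1/B$. In Cases 2 and 3 we will have $B_+\le X^2$, so that $\theta\le B_+^{-\kappa}$, and the directions of all vectors $u\in U$ will be within $B^{-a_0}$ of $z$. Lemma \ref{target} then guarantees that $D(u)\ne0$, that $|g(u)|\ge B^{-a_0}\|u\|$, and that the angle condition of Lemma \ref{finish} holds.

Case 2 is the case when there are $T\in[X^{2/3},X^{3/2}]$ and $w_0\in\Lambda\nz$ with
$$\|w_0\|\le T,\qquad|g(w_0)|\le B^{-A_2}T^{1-k}.$$
Apply \eqref{round} to $x=B^aTz+2B^cT^{1-l}\phi(\alpha)$, where $a$ is a new constant. Let $U$ consist of the vectors $u=Ny+jv$ with $j\equiv1\pmod N$ and $|j|\le T$. They satisfy
$$
\|u-NB^aTz\|\ll B^cT,\qquad f(u)\asymp B^cT^{1-l}.
$$
Fix $a$, independently of $A_2$, so large that their directions are within $B^{-a_0}$ of $z$ and $|\tau_u|\ge2\vartheta HT^{l+2\gamma}$; note that $T^{2\gamma}\le B$. Lemma \ref{finish} applies with some $B_+\approx T$. By Lemma \ref{cover}, $\beta_u$ is covered on $[B,T]$. Also $|w_0(\beta_u)|\preceq B^{-A_2}T^{-n}$, so for large $A_2$ the vector $w_0$ covers $\beta_u$ on $[T,B_+]$. This settles Case 2.

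\subsection{Case 3: no very good approximations}

Now $A_2$ is fixed as well. We assume \eqref{Q}, and also that for $T\in[X^{2/3},X^{3/2}]$
\begin{equation}\label{W}
w\in\Lambda\nz,\quad\|w\|\le T\quad\Longrightarrow\quad|g(w)|>B^{-A_2}T^{1-k}.
\end{equation}
Here the new nodes are reached through a linking vector. Its existence comes from the smallness of the angle.

\begin{lemma}\label{link}
There are $T\approx X$ and $y\in\Z^d$ with $\|y\|\le T$, $|g(y)|\approx X$ and $|f(y)|\approx X^{1-l}$ such that $s(\tau)$ is covered on $[B,2T]$ whenever $|\tau|\ge|\tau_y|/2$.
\end{lemma}

\begin{proof}
Let $\bar y_1,\dots,\bar y_l\in\bar\Lambda$ realize the successive minima $\mu_1\le\dots\le\mu_l$ of $\|\cdot\|_X$. Recall that $\mu_i\approx1$ and $\prod\mu_i\asymp1$. We exhibit two candidates for $y$.

The forms $f$ and $(1-\vartheta^2)^{-1/2}g$ are part of an orthonormal coordinate system on $W^\perp$. Expand the inequality $|\det(\bar y_1,\dots,\bar y_l)|\ge1/H$ along the second of these coordinates. We get $\sum_j|g(\bar y_j)|/(\mu_jX)\gg1$, so $|g(\bar y_j)|\gg\mu_jX$ for some $j$. A nearby integer lift $y$ of $\bar y_j$ has $\|y\|\le T:=3\mu_jX$, $|g(y)|\gg\mu_jX$ and
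$$
|\tau_y|\gg HX^l\gg(\vartheta\mu_j^l)^{-1}\cdot\vartheta HT^l.
$$

For the second candidate, add to $\bar y_1$ a vector of $W$ of length $\mu_1X$ on which $g=\pm\vartheta\mu_1X$, with the sign of $g(\bar y_1)$. An integer lift $y$ of $\bar y_1$ near this sum has $\|y\|\le T:=3\mu_1X$, $|g(y)|\gg\vartheta\mu_1X$ and
$$
|\tau_y|\gg\vartheta HX^l\gg\mu_1^{-l}\cdot\vartheta HT^l.
$$

If $\mu_1^l\le\vartheta^{1/l}$, take the second candidate. Otherwise $\vartheta\mu_j^l\ll\vartheta\mu_1^{-l(l-1)}\le\vartheta^{1/l}$, and we take the first. In both cases $|\tau_y|\gg B^{\kappa/d}\vartheta HT^l$. Since $(2T)^{2\gamma}\le X^{4\gamma}=B^{4\kappa/(5d)}$, Lemma \ref{cover} applies with $2T$ in place of $T$. The lower bound for $|f(y)|$ follows from \eqref{Q}.
\end{proof}

Fix these $y$ and $T$, and note that $|\tau_y|\approx X^l$. For a constant $a$, the vector
$$x=B^aX\big(z-g(z)\phi(\alpha)/\tau_y\big)$$
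satisfies $f(x)\tau_y+g(x)=0$. Round it by \eqref{round} at scale $X$. The rounded vector and its translates by the $l$ vectors \eqref{basis} span $\R^d/W$. By \eqref{kl} we can choose among them $k+1$ vectors $x_0,\dots,x_k$ that are independent modulo $W$. With $\lambda_i=f(x_i)/f(y)$ they satisfy
\begin{equation}\label{xi}
\|x_i-B^aXz\|\le B^{c'}X,\qquad|g(x_i)-\lambda_ig(y)|=|f(x_i)\tau_y+g(x_i)|\le B^{c'}X,
\end{equation}
where $c'\ge1$ does not depend on $a$. Fix $a=c'+a_0+2$. Then $|\lambda_i|\approx1$. Applying \eqref{Q} to $\sum n_ix_i$ we obtain
\begin{equation}\label{indep}
\Big|\sum_{i=0}^kn_i\lambda_i\Big|\succeq S^{1-l}\qquad\text{for integers $n_i$ with }0<\max|n_i|\le S\le X^{1/3}.
\end{equation}

Let $e\in W$ be the shortest vector with $g(e)=1$, so that $\|e\|=1/\vartheta\le B$. For $w\in W$ put $w^\flat=w-g(w)e$. The following lemma is proved in \S\ref{technical}.

\begin{lemma}\label{kronecker}
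For every large $a_1$ there is $a_2$, independent of $C$, with the following property. If $C$ and $B$ are large, then there are $i\in\{0,\dots,k\}$ and $Z\in N\Z\cap[B^{a_1},B^{a_2}]$ such that for all $t_1,t_2\in\R$ the system
\begin{equation}\label{inhom}
\begin{aligned}
|g(w_1)-t_1|&\le B^{a_2},&\qquad\|w_1^\flat\|&\le T/2,\\
|g(w_2)-Z\lambda_ig(w_1)-t_2|&\le Z^{-2d}X^{1-k},&\|w_2^\flat\|&\le ZX
\end{aligned}
\end{equation}
has a solution $w_1,w_2\in N\Lambda$.
\end{lemma}

In what follows the exponents implied by $\preceq$ do not depend on $a_1,a_2$. Put $\lambda=Z\lambda_i$; for large $a_1$ we have $|\lambda|\ge1$. Take $t_2=\lambda g(y)-g(Zx_i+v)$, and let $t_1$ run through the multiples of $3B^{a_2}$ with $|t_1|\le X^{1-\delta/2}$. For each $t_1$ choose a solution of \eqref{inhom} and set
$$
\tilde y=y+w_1,\qquad u=Zx_i+v+w_2.
$$
Let $U$ be the set of these $u$. Then $u\equiv v\pmod N$, $\ \|\tilde y\|\le2T$, and
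\begin{equation}\label{parallel}
f(u)=\lambda f(\tilde y)=\lambda f(y),\qquad|g(u)-\lambda g(\tilde y)|\le Z^{-2d}X^{1-k}.
\end{equation}
By \eqref{xi} we have $|g(w_2)|\ll ZB^{c'}X$, and hence $\|u-ZB^aXz\|\ll ZB^{c'+1}X$. So the direction of $u$ is within $B^{-a_0}$ of $z$. By \eqref{parallel} the values $g(u)$ differ pairwise by at least $1$, and $|\tau_u/\tau_y-1|\le1/8$. Thus Lemma \ref{finish} applies with some $B_+\approx ZX$, and by Lemma \ref{link} the zero $\beta_u=s(\tau)$ is covered on $[B,2T]$.

Finally, apply \eqref{taylor} to $\lambda\tilde y-u$, on which $f$ vanishes. The error term is $\preceq ZX^{1-l}\le ZX^{-k}$. Hence \eqref{parallel} gives $|\tau\lambda\,\tilde y(\beta_u)|\le2Z^{-2d}X^{1-k}$, and so
$$
|\tilde y(\beta_u)|\preceq Z^{-2d}X^{-n}.
$$
On the other hand, $B_+^{-n-\gamma}\succeq Z^{-n}X^{-n}$. For large $a_1$ the nonzero vector $\tilde y$ therefore covers $\beta_u$ on $[2T,B_+]$. This settles Case 3 and proves Proposition \ref{children}.\qed

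\section{Proof of the main results}\label{proofs}

\subsection{Proof of Theorem \ref{curves}}

Fix $\delta$, and take $C\ge a_0$ as in Proposition \ref{children}. We first find a node with $B$ arbitrarily large. Let $\alpha_0$ be the midpoint of $J$, and take $z$ from Lemma \ref{target} for $\alpha_0$ and $\theta=B^{-\kappa}$. Note that $\theta^{a_0}\ge B^{-1/10}$. For each integer $0\le j\le B^{1/4}$ choose $u_j\in v_0+N\Z^d$ at distance $O(1)$ from $\frac12Bz+jB^{1/4}\phi(\alpha_0)$. Then $u_j(\alpha_0)=O(B^{1/2})$, and $|u_j'|\gg B^{9/10}$ on the $B^{-1/10}$-neighborhood of $\alpha_0$. So $u_j$ has a zero $\beta_j=\alpha_0+O(B^{-2/5})$, and $(u_j,\beta_j,B)$ satisfies (N1) and (N2). The points $\beta_j$ are distinct, because $u_i-u_j$ does not vanish near $\alpha_0$ for $i\ne j$. By Lemma \ref{sparse} one of these triples also satisfies (N3).

Starting from this node, Proposition \ref{children} produces an infinite tree of nodes. The intervals of the children of a node are disjoint and lie in the interval of their parent. Enumerate the zeros in $J$ of nonzero integer vectors as $s_1,s_2,\dots$. In the $i$th generation delete the node, if any, whose interval contains $s_i$, together with its descendants. Let $\mathcal K$ be the resulting Cantor set. Its points correspond to totally irrational vectors.

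Let $s\in\mathcal K$ belong to the branch $(v_i,\alpha_i,B_i)$, and let $t\in[B_i,B_{i+1}]$. Since $\alpha_{i+1}$ is covered on this interval, there is $u\in\Z^d\nz$ with $\|u\|\le t$ and
$$
|u(s)|\le t^{-n-\gamma}+tB_{i+1}^{-d-2}\le2t^{-n-\gamma}.
$$
So the corresponding point of $\mathcal C$ is $\psi_w$-uniform with $w=n+\gamma/2$.

An open set meeting $\mathcal K$ contains intervals of nodes with $B$ arbitrarily large. It therefore contains at least $B_+^{1-\delta}-1$ points of $\mathcal K$ that are $\frac12B_+^{-d-\delta}$ apart, with $B_+$ arbitrarily large. Thus every nonempty open subset of $\mathcal K$ has upper box dimension at least $\frac{1-\delta}{d+\delta}$. By Baire's theorem, in any countable cover of $\mathcal K$ some member is dense in such a subset. Hence $\dim_P\mathcal K\ge\frac{1-\delta}{d+\delta}$, and it remains to take $\delta$ small.\qed

\subsection{Proof of Theorem \ref{manifolds}}

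We use a standard slicing inequality.

\begin{lemma}\label{slice}
Let $\mathcal A\subset\R^h\times\R^{h'}$. For almost every $y\in\R^h$ the slice $\mathcal A_y$ is empty or satisfies $\dim_P\mathcal A_y\le\dim_P\mathcal A-h$.
\end{lemma}

\begin{proof}
Let $\nu>\dim_P\mathcal A$. After a countable decomposition we may assume that $\mathcal A$ meets $O(2^{i\nu})$ dyadic cubes of side $2^{-i}$. The number of these cubes lying over $y$ has integral $O(2^{i(\nu-h)})$. By the Borel--Cantelli lemma, for almost every $y$ this number is at most $i^22^{i(\nu-h)}$ for all large $i$.
\end{proof}

If $\dim\cM=1$, no subarc of $\cM$ lies in a rational hyperplane or an exceptional line, by analyticity. So Theorem \ref{curves} gives the result. If $\dim\cM\ge2$, use an analytic chart to foliate an open subset of $\mathcal U$ by coordinate arcs. There are countably many rational hyperplanes and exceptional lines, and each meets $\cM$ in a null set. So almost every leaf satisfies the assumptions of Theorem \ref{curves}, and meets $\VSing_n^*$ in a set of packing dimension at least $\frac1{n+1}$. Lemma \ref{slice} gives
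$$\dim_P(\mathcal U\cap\VSing^*_n)\ge\dim\cM-1+\tfrac1{n+1},$$
as required.\qed

\section{On the optimality of Theorems \ref{curves} and \ref{manifolds}}\label{optimal}

\begin{proposition}\label{sharp}
Let $n\ge2$ and let $\cM\subset\R^n$ be a connected analytic submanifold of positive dimension. For almost every $\bb\in\R^n$, both $\Sing_n$ and $\VSing_n^*$ meet $\cM+\bb$ in a set of packing dimension exactly $\dim\cM-\frac n{n+1}$.
\end{proposition}

\begin{proof}
Almost every translate satisfies (iii), which gives the lower bound. The set $\{(\bb,\bx)\in\R^n\times\cM:\bb+\bx\in\Sing_n\}$ is a diffeomorphic image of $\Sing_n\times\cM$. By Theorem \ref{thmC} its packing dimension is at most $n-\frac n{n+1}+\dim\cM$. Now apply Lemma \ref{slice}.
\end{proof}

\begin{proposition}\label{hausdorff}
There are lines $\ell\subset\R^3$ satisfying {\rm(iii)} with $\dim_H(\ell\cap\VSing_3)=0$.
\end{proposition}

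\begin{proof}
Parametrize lines as $\ba+s\bb$ with $\bb\ne0$. Exceptional lines are dense: take $\ba=\ba_1+\sqrt2\,\ba_2$ and $\bb=\bb_1+\sqrt2\,\bb_2$ with rational $\ba_i,\bb_i$ and with $\ba_2,\bb_1,\bb_2$ linearly independent.

Let $S_j(\ba,\bb)$ be the set of $s\in[-j,j]$ such that \eqref{system}, with $\bx=\ba+s\bb$ and $\psi=\psi_{3+1/j}$, is solvable for all $t\ge j$. This is a closed condition on $(\ba,\bb,s)$. Hence, for given $i$ and $j$, the pairs $(\ba,\bb)$ for which $S_j$ has a finite cover by open intervals $I$ with $\sum|I|^{1/i}<1/i$ form an open set. This set is dense, since $S_j$ is compact and countable for exceptional lines by Proposition \ref{exceptional}. So $\dim_H\bigcup_jS_j=0$ for a residual set of pairs. The pairs violating (iii) form a meagre set.
\end{proof}

We do not know whether $\dim_H(\cM\cap\Sing_n^*)\ge\dim\cM-\frac n{n+1}$ for every $\cM$ satisfying (iii).

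\section{Proof of Lemma \ref{kronecker}}\label{technical}

We use Khintchine's flatness theorem (see \cite{KL}): if a translate of a symmetric convex body contains no point of a lattice, then some nonzero linear form, integral on the lattice, is bounded on the body by a constant depending only on the dimension.

Put $e_*=X^{1-k}e$ and $g_*=X^{k-1}g$, so that $w=g_*(w)e_*+w^\flat$ for $w\in W$. Equip $W$ with the norm $\|w\|_*=\max(|g_*(w)|,\|w^\flat\|/X)$. By \eqref{W}, for $1\le S\le X^{1/3}$,
\begin{equation}\label{Wstar}
w\in N\Lambda\nz,\quad\|w\|_*\le S\quad\Longrightarrow\quad|g_*(w)|\succeq S^{1-k}.
\end{equation}
By \eqref{Wstar} and Minkowski's second theorem, $N\Lambda$ contains independent vectors $\ell_1,\dots,\ell_k$ with $\|\ell_h\|_*\approx1$.

Choose constants $a_1=\nu_1<\nu_2<\dots<\nu_k<a_2$, each large in terms of the previous one, and put $Z_j=N\lceil B^{\nu_j}\rceil$. Suppose that the conclusion fails for every $i\in\{0,\dots,k\}$ and every $Z=Z_j$. The system \eqref{inhom} defines a translate of the symmetric convex body in $W\times W$ given by $t_1=t_2=0$. So there are linear forms $\xi_{ij},\zeta_{ij}$ on $W$, integral on $N\Lambda$ and not both zero, such that $\xi_{ij}(w_2)-\zeta_{ij}(w_1)=O(1)$ on that body. This gives, for all $w\in W$,
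\begin{gather}
|\xi_{ij}(e_*)|\ll Z_j^{2d},\qquad|\xi_{ij}(w^\flat)|\ll\|w\|_*/Z_j,\qquad|\zeta_{ij}(w^\flat)|\preceq\|w^\flat\|/X,\label{dual1}\\
|Z_j\lambda_i\,\xi_{ij}(e)-\zeta_{ij}(e)|\ll B^{-a_2}.\label{dual2}
\end{gather}
Since $k\ge1$, \eqref{dual2} also holds with $e_*$ in place of $e$. In particular, the integers $\xi_{ij}(\ell_h)$ and $\zeta_{ij}(\ell_h)$ are at most $Z_j^{O(1)}$ in absolute value.

\smallskip\noindent{\bf Step 1:} $|\xi_{ij}(e_*)|\succeq1$. If $\xi_{ij}=0$, then \eqref{dual1} and \eqref{dual2} give $|\zeta_{ij}|<1$ on a basis of $N\Lambda$ of Euclidean norm $\preceq1$. Then $\zeta_{ij}=0$ too, which is excluded. So $|\xi_{ij}(\ell_h)|\ge1$ for some $h$. As $|\xi_{ij}(\ell_h^\flat)|\le1/2$ for large $a_1$, the claim follows.

\smallskip\noindent{\bf Step 2:} for each $i$ the forms $\xi_{i1},\dots,\xi_{ik}$ are linearly independent. Suppose that $\xi_{ij}$, with $2\le j\le k$, is a combination of its predecessors. By Cramer's rule these predecessors have a common zero $w\in N\Lambda\nz$ with $\|w\|_*\le Z_{j-1}^{O(1)}$. Then $\xi_{ij}(w)=0$, and Step 1 and \eqref{dual1} give $|g_*(w)|\le Z_{j-1}^{O(1)}/Z_j$. This contradicts \eqref{Wstar} when $\nu_j$ is large in terms of $\nu_{j-1}$.

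\smallskip\noindent{\bf Step 3:} a near relation among the $\lambda_i$. Put $\xi=\xi_{01}$. By Step 2, for each $i$ there are integers $q_i\ne0$ and $n_{ij}$ of size at most $Z_k^{O(1)}$ with $q_i\xi=\sum_jn_{ij}Z_j\xi_{ij}$. Put $\zeta_i=\sum_jn_{ij}\zeta_{ij}$. By \eqref{dual2},
$$
|q_i\lambda_i\,\xi(e_*)-\zeta_i(e_*)|\le Z_k^{O(1)}B^{-a_2}.
$$
The $k+1$ forms $\zeta_0,\dots,\zeta_k$ on the $k$-dimensional space $W$ satisfy a nontrivial integer relation $\sum n_i\zeta_i=0$ with $|n_i|\le Z_k^{O(1)}$. Together with Step 1 this yields
$$
\Big|\sum_{i=0}^kn_iq_i\lambda_i\Big|\le Z_k^{O(1)}B^{-a_2}.
$$
For $a_2$ large in terms of $\nu_k$ this contradicts \eqref{indep}. All values of $S$ used in \eqref{Wstar} and \eqref{indep} were at most $Z_k^{O(1)}$, hence at most $X^{1/3}$ for large $C$.\qed

\end{document}
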